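\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[utf8]{inputenc}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\homeo}{\mathrm{Homeo}}
\newcommand{\rot}{\mathrm{Rot}}

\newtheorem{theo}{Theorem}
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}

\begin{document}
\sloppy

\title{An index for plane curves and the Milnor--Wood inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using an almost additive index between pairs of Jordan curves of equal area, we prove that area preserving actions of surface groups on the plane satisfy the Milnor--Wood inequality. Using an index for Brouwer homeomorphisms, we show that real analytic actions do not. This answers two questions from the problem list of Nariman and Yazdi, the second of which is due to Calegari.
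\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Description of the results}

\subsection{The Euler number on the circle and on the plane}\label{ss.euler}

Let $\Gamma_g=\langle \alpha_1,\beta_1,\dots,\alpha_g,\beta_g \mid [\alpha_1,\beta_1]\cdots[\alpha_g,\beta_g]\rangle$ be the fundamental group of the closed oriented surface of genus $g\geq1$, where $[\alpha,\beta]=\alpha\beta\alpha^{-1}\beta^{-1}$. Assume that $\Gamma_g$ acts on the circle. (All the actions in this paper preserve the orientation.) If we lift the generators to the real line, the product of commutators becomes the translation by an integer $e$, called the \emph{Euler number} of the action. The Milnor--Wood inequality (\cite{Mil,Woo}) states that
$$|e|\leq 2g-2 .$$

The same definition makes sense on the plane. By Kneser's theorem (\cite{Kne}), the group $\homeo^+(\bbR^2)$ deformation retracts onto the group of rotations. Its universal cover, whose elements are the homotopy classes of isotopies starting at the identity, is therefore a central extension by $\bbZ$. The kernel is generated by the full turn $\zeta$. Given an action of $\Gamma_g$ on the plane, we lift the generators to this cover and define $e$ by
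$$[\tilde\alpha_1,\tilde\beta_1]\cdots[\tilde\alpha_g,\tilde\beta_g]=\zeta^{e}.$$
This is the Euler number of the associated flat plane bundle. In particular it is multiplied by $d$ when the action is restricted to a subgroup of index $d$.

Now the inequality fails. Bestvina found an action of $\Gamma_1=\bbZ^2$ by homeomorphisms with $e\neq0$. Calegari proved that every integer is the Euler number of a $C^\infty$ action of $\Gamma_2$, whereas $e=0$ for every $C^1$ action of $\bbZ^2$ (see \cite{Cal} for all these results). Which natural hypotheses restore the inequality? The problem list \cite{NY} records two candidates. Question 3.17 there, due to Calegari, asks whether the inequality holds for analytic actions. Question 3.18 asks whether it holds for volume preserving actions. We answer both.

\subsection{Area preserving actions and analytic actions}

Fix $V\in(0,+\infty]$, and let $P$ be the open round disk of area $V$ centered at the origin, endowed with the Lebesgue measure. The main case is $V=+\infty$, that is, $P=\bbR^2$. Up to a homeomorphism, these models account for every measure on the plane which has no atom and is finite on compact sets and positive on non empty open sets (\cite{OU,BE}). In particular they account for every area form.

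\begin{theo}\label{t.area}
Every action of $\Gamma_g$ on $P$ by area preserving homeomorphisms satisfies $|e|\leq 2g-2$.
\end{theo}

No differentiability is assumed. On $\bbR^2$ the statement is optimal. Indeed each integer allowed by the inequality is the Euler number of a representation in $\mathrm{PSL}(2,\bbR)$ (\cite{Gol}), and a radial area preserving map identifies the hyperbolic plane with $\bbR^2$.

McDuff proved that the group of volume preserving diffeomorphisms of $\bbR^n$ is perfect when $n\geq3$ (\cite{McD}). The estimate behind Theorem~\ref{t.area} shows that this is false when $n=2$.

\begin{theo}\label{t.perfect}
The map $z\mapsto e^{i|z|^2}z$ is not a product of commutators of orientation and area preserving homeomorphisms of $\bbR^2=\bbC$. Hence neither this group of homeomorphisms nor its subgroup of diffeomorphisms is perfect.
\end{theo}

Theorems~\ref{t.area} and~\ref{t.perfect} are proved in section~\ref{s.area}. Analyticity, on the other hand, imposes no restriction.

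\begin{theo}\label{t.analytic}
For every $g\geq2$ and every integer $n$, there is an action of $\Gamma_g$ on $\bbR^2$ by real analytic diffeomorphisms whose Euler number is $n$.
\end{theo}

Genus one must be excluded because of Calegari's theorem on $\bbZ^2$. The proof is given in section~\ref{s.analytic}, which may be read independently.

\subsection{The index for star-shaped curves}

We use the coordinates $(\theta,p)$ on $P\setminus\{0\}$, where $\theta\in\bbS^1=\bbR/\bbZ$ is the polar angle counted in turns, and $p=\pi|z|^2\in(0,V)$. The area element is $d\theta\,dp$.

A star-shaped curve that encloses area $A$ has an equation $p=A+u'(\theta)$ for some function $u$ on the circle. Since $p>0$, the map $\theta\mapsto\theta+u(\theta)/A$ is the lift of a circle homeomorphism. Given two such curves, with functions $u_1$ and $u_2$, it follows that the range of $u_1-u_2$ is an interval of length less than $A$. Let us call its midpoint the index of the pair. One checks easily that this index is additive up to an error of $A/2$, and this is one way to prove the classical Milnor--Wood inequality.

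The images of a large circle under an area preserving action all enclose the same area, but they may be very far from star-shaped. Our extension of the index to them resembles the scheme by which Le Roux (\cite{LeR}) extended the Poincar\'e index from pairs of leaves of a foliation to pairs of orbits of a Brouwer homeomorphism. One measures the index in coordinates adapted to the pair, one proves that the choice of such coordinates is irrelevant, and one shows that for three objects additivity fails by at most one half. In \cite{LeR} the necessary input is Handel's homotopy Brouwer theory. Here it is the theory of generating functions.

\subsection{Definition of the index}\label{ss.def}

Let $\cG$ be the group of time one maps of compactly supported Hamiltonian isotopies of the annulus $\bbS^1\times(0,V)$. Each $f\in\cG$ determines two compactly supported smooth functions. The first one is the \emph{angular displacement} $\delta_f$, which satisfies $\theta\circ f=\theta+\delta_f$ modulo $1$. The second one is the \emph{action} $a_f$, which satisfies $da_f=f^*(p\,d\theta)-p\,d\theta$. By uniqueness,
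$$\delta_{fh}=\delta_f\circ h+\delta_h,\qquad a_{fh}=a_f\circ h+a_h .$$

Let $A\in(0,V)$. Consider the pairs $(L,u)$, where $L$ is a smooth Jordan curve in the annulus and $u:L\to\bbR$ is a primitive of the restriction of $(p-A)\,d\theta$. The group $\cG$ acts on these pairs by
$$f\cdot(L,u)=\big(f(L),\ (u+a_f-A\delta_f)\circ f^{-1}\big).$$
Let $O_A$ be the circle $\{p=A\}$ with the zero function. The elements of the orbit $\cG\cdot O_A$ will be called the \emph{marked curves of area $A$}.

Viterbo associates to a marked curve $\Lambda=(L,u)$ two numbers $c_-(\Lambda)\leq c_+(\Lambda)$, whose definition is recalled in section~\ref{ss.tools}. For a star-shaped curve they are the minimum and the maximum of $u$. Given two marked curves $\Lambda_1,\Lambda_2$ of area $A$, choose $\Phi\in\cG$ that straightens the first one, $\Phi\cdot\Lambda_1=O_A$, and let
$$I(\Lambda_1,\Lambda_2)=-\frac12\big(c_-(\Phi\cdot\Lambda_2)+c_+(\Phi\cdot\Lambda_2)\big).$$
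We will check in section~\ref{ss.invariance} that this \emph{index} does not depend on $\Phi$.

\subsection{Quasi-additivity}

Let $w(A)=\min(A,V-A)$. Thus $w(A)=A$ when $P=\bbR^2$.

\begin{theo}\label{t.qa}
Any three marked curves of area $A$ satisfy
$$\big|I(\Lambda_1,\Lambda_2)+I(\Lambda_2,\Lambda_3)+I(\Lambda_3,\Lambda_1)\big|\leq\frac12\,w(A).$$
\end{theo}

This is proved in section~\ref{s.qa}. The essential feature is that the bound does not depend on how far from the origin the curves travel, since we have no control on the behaviour of an action near infinity. When $P=\bbR^2$ the constant $1/2$ cannot be lowered: otherwise the argument of section~\ref{s.area} would exclude the Fuchsian actions.

\subsection{Acknowledgements}

We owe to \cite{LeR} the way winding numbers and connectedness are combined in section~\ref{s.analytic}. The example in that section starts from Bestvina's, and the index used there is akin to Calegari's writhe (\cite{Cal}).

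For Lagrangians that stay in a \emph{bounded} part of a cotangent bundle, a uniform bound on $c_+-c_-$ was conjectured by Viterbo. It was proved by Shelukhin for a class of manifolds that includes the circle (\cite{She}), and by Guillermou--Vichery and Viterbo for homogeneous spaces (\cite{GV,Vit22}). The link between such bounds and quasi-morphisms appears in \cite{MVZ}. Proposition~\ref{p.width} below is a one-sided version for the circle, with the optimal constant. Its proof borrows from \cite{GV,Vit22} the idea of comparing a Lagrangian with its own rotated copies.

\section{The index}

\subsection{Basic tools on generating functions}\label{ss.tools}

The material of this subsection is classical, see \cite{Vit92,The}. Homology is taken with coefficients in $\bbZ/2$.

Let $M$ be a closed connected manifold. A smooth function $S(x,\xi)$ on $E=M\times\bbR^N$ is \emph{quadratic at infinity} if there is a non degenerate quadratic form $Q(\xi)$ such that $S-Q$ and its differential are bounded. By a \emph{family} of such functions we mean a smooth family $(S_s)$, indexed by a compact interval, with a common form $Q$, and such that $S_s-Q$ and its first derivatives, including the derivative in $s$, are uniformly bounded.

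Let $d$ be the index of $Q$, and let $E^-=\{Q\leq-b\}$ with $b>0$. Then $H_*(E,E^-)\simeq H_{*-d}(M)$. The non zero classes of degrees $d$ and $d+\dim M$ are called the \emph{bottom class} and the \emph{top class}. A \emph{cycle} will always be a cycle relative to $E^-$, with $b$ so large that $E^-$ is included in all the sublevel sets under consideration. The inclusions between the various sets $E^-$ are homotopy equivalences, so the value of $b$ is irrelevant, and we may decrease it by a bounded amount in the course of an argument.

The number $c_-(S)$ is the infimum of the $a$'s such that the bottom class is represented by a cycle in $\{S\leq a\}$. The number $c_+(S)$ is defined likewise with the top class. We will use three standard properties.
\begin{itemize}
\item[(a)] If $S$ has no critical value in $[a,+\infty)$, then the natural map $H_*(\{S\leq a\},E^-)\to H_*(E,E^-)$ is an isomorphism.
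\item[(b)] (Duality) $c_+(-S)=-c_-(S)$.
\item[(c)] (K\"unneth formula) The function $S(x,\xi)+S'(x',\xi')$, over the base $M\times M'$, has $c_+$ equal to $c_+(S)+c_+(S')$.
\end{itemize}

\begin{lemm}\label{l.transport}
Let $(S_s)_{s\in[s_0,s_1]}$ be a family of functions quadratic at infinity, and let $m\in\bbR$. Assume that for every $s$, the inequality $\partial_sS_s<m$ holds at every critical point of $S_s$. Then there is an isotopy $(\Psi_s)$ of $E$, with $\Psi_{s_0}=\mathrm{Id}$, such that
$$S_s\circ\Psi_s\leq S_{s_0}+m(s-s_0).$$
In particular $c_\pm(S_{s_1})\leq c_\pm(S_{s_0})+m(s_1-s_0)$.
\end{lemm}

\begin{proof}
The norm of the gradient $\nabla S_s$ tends to infinity with $\xi$, uniformly in the other variables. It does not vanish on the closed subset $\{\partial_sS_s\geq m\}$ of $[s_0,s_1]\times E$, so it has a positive lower bound there. For $K>0$, the time dependent vector field $-K\nabla S_s/(1+|\nabla S_s|^2)$ is bounded, and thus generates an isotopy $(\Psi_s)$. The derivative of $S_s$ along its trajectories is
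$$\partial_sS_s-K\frac{|\nabla S_s|^2}{1+|\nabla S_s|^2}.$$
Since $\partial_sS_s$ is bounded, this is everywhere at most $m$ when $K$ is large enough. This gives the first inequality. It implies that $Q$ increases by a bounded amount along the trajectories. Hence the isotopy preserves the homology classes of cycles, and the last assertion follows.
\end{proof}

Now take $M=\bbS^1$. A function $S$ quadratic at infinity \emph{generates} a marked curve $(L,u)$ of area $A$ if $0$ is a regular value of $\partial_\xi S$, and the map
$$(\theta,\xi)\mapsto\big(\theta,\,A+\partial_\theta S(\theta,\xi)\big)$$
is a diffeomorphism from $\{\partial_\xi S=0\}$ onto $L$ under which $S$ corresponds to $u$.

\begin{theo*}[Sikorav, Viterbo, Th\'eret, \cite{Sik,Vit92,The}]~
\begin{enumerate}
\item Every marked curve $\Lambda$ is generated by some function $S$. The numbers $c_\pm(S)$ depend only on $\Lambda$, and are denoted by $c_\pm(\Lambda)$.
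\item For all $f,h\in\cG$,
$$c_+(fh\cdot O_A)\leq c_+(f\cdot O_A)+c_+(h\cdot O_A),\qquad c_-(f\cdot O_A)=-c_+(f^{-1}\cdot O_A).$$
\item For $f\in\cG$ and $0<A_0<A_1<V$, the marked curves $f\cdot O_A$, $A\in[A_0,A_1]$, are generated by a family $(S_A)$.
\end{enumerate}
\end{theo*}

These results are usually stated for the images of the zero section of $T^*\bbS^1=\bbS^1\times\bbR$ under compactly supported Hamiltonian diffeomorphisms; see also \cite[section 2]{MVZ} for point 2. To get our formulation, extend the elements of $\cG$ by the identity and conjugate them by the translation $p\mapsto p-A$. The additive constant in $S$ is fixed by $u$. When $A$ varies, the conjugates of a given $f$ form a Hamiltonian isotopy, so point 3 is the existence of generating functions along such an isotopy.

\subsection{Proof of the invariance}\label{ss.invariance}

In this subsection $A$ is fixed. We write $c_\pm(f)$ for $c_\pm(f\cdot O_A)$, and we let
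$$i_A(f)=-\tfrac12\big(c_-(f)+c_+(f)\big).$$
By point 2 of the above theorem, $c_+$ is subadditive, $c_-$ is superadditive, and $i_A(f^{-1})=-i_A(f)$.

\begin{lemm}\label{l.invariance}
The index $I(\Lambda_1,\Lambda_2)$ does not depend on the choice of $\Phi$. For all $f_1,f_2\in\cG$ we have $I(f_1\cdot O_A,f_2\cdot O_A)=i_A(f_1^{-1}f_2)$.
\end{lemm}

\begin{proof}
Two choices of $\Phi$ differ by left composition with some $k\in\cG$ that fixes $O_A$. Since $O_A$ is generated by the zero function, $c_\pm(k)=c_\pm(k^{-1})=0$. For every $f$, subadditivity gives $c_+(kf)\leq c_+(f)=c_+(k^{-1}kf)\leq c_+(kf)$. In the same way $c_-(kf)=c_-(f)$. This proves the independence. The formula is obtained by choosing $\Phi=f_1^{-1}$.
\end{proof}

\subsection{Change of area}

The number $i_A(f)$ is the index between the round circle of area $A$ and its image. Its variation with $A$ records how much $f$ turns around the origin.

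\begin{lemm}\label{l.area}
Let $f\in\cG$, and assume that $\delta_f>m$ on the annulus $\{A_0\leq p\leq A_1\}$. Then
$$i_{A_1}(f)-i_{A_0}(f)\geq m(A_1-A_0).$$
\end{lemm}

\begin{proof}
Write $f(\theta,A)=(\Theta,\Pi)$, with $\Theta=\theta+\delta_f(\theta,A)$. The definition of the action gives $\partial_Aa_f=\Pi\,\partial_A\delta_f$. Let $(S_A)$ be a family that generates the marked curves $f\cdot O_A$. The set $\{\partial_\xi S_A=0\}$ is parametrized by $\theta\mapsto(\Theta,\xi)$, where $\xi$ depends smoothly on $(\theta,A)$ by the implicit function theorem, and
$$\partial_\theta S_A(\Theta,\xi)=\Pi-A,\qquad S_A(\Theta,\xi)=a_f(\theta,A)-A\,\delta_f(\theta,A).$$
We differentiate the last equality with respect to $A$, and get
$$(\partial_AS_A)(\Theta,\xi)+(\Pi-A)\,\partial_A\delta_f=\Pi\,\partial_A\delta_f-\delta_f-A\,\partial_A\delta_f .$$
Thus $(\partial_AS_A)(\Theta,\xi)=-\delta_f(\theta,A)<-m$. This applies in particular to all the critical points of $S_A$. By Lemma~\ref{l.transport}, $c_\pm(S_{A_1})\leq c_\pm(S_{A_0})-m(A_1-A_0)$, which gives the result.
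\end{proof}

\section{Quasi-additivity}\label{s.qa}

Theorem~\ref{t.qa} rests on the following bound.

\begin{prop}\label{p.width}
Every marked curve $\Lambda$ of area $A$ satisfies $c_+(\Lambda)-c_-(\Lambda)\leq w(A)$.
\end{prop}

We first explain how the theorem follows.

\begin{proof}[Proof of Theorem~\ref{t.qa}]
We keep the notation of section~\ref{ss.invariance}. Write $\Lambda_j=f_j\cdot O_A$, and let $f=f_1^{-1}f_2$ and $h=f_2^{-1}f_3$. By Lemma~\ref{l.invariance}, we have to prove that
\begin{equation}\label{e.qa}
|i_A(f)+i_A(h)-i_A(fh)|\leq\tfrac12\,w(A).
\end{equation}
Subadditivity, applied to $f=(fh)h^{-1}$ and to $h=f^{-1}(fh)$, yields
$$c_+(f)+c_-(h)\leq c_+(fh),\qquad c_-(f)+c_+(h)\leq c_+(fh).$$
We average these inequalities and use the proposition:
$$-i_A(f)-i_A(h)\leq c_+(fh)\leq-i_A(fh)+\tfrac12\,w(A).$$
This is one half of~\eqref{e.qa}. The other half is obtained by replacing $(f,h)$ with $(h^{-1},f^{-1})$.
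\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.width}]
Let $S$ be a function on $\bbS^1\times\bbR^N$ that generates $\Lambda=(L,u)$. For $s\in\bbR$, consider on $Y=\bbS^1\times\bbR^{N}\times\bbR^N$ the function
$$G_s(\theta,\xi,\eta)=S(\theta-s,\xi)-S(\theta,\eta).$$
It is quadratic at infinity, for the form $Q(\xi)-Q(\eta)$ which has index $N$. Since $G_{s+1}=G_s$, these functions also define a single function $G$ on $E=\bbS^1\times Y$, which is quadratic at infinity over the two-torus. In the coordinates $(\theta-s,\theta)$ of the torus the variables separate, and properties (b) and (c) give
$$c_+(G)=c_+(S)+c_+(-S)=c_+(\Lambda)-c_-(\Lambda).$$
Fix $\varepsilon>0$. We are going to represent the top class of $E$ by a cycle in $\{G\leq A+\varepsilon\}$. This relies on two observations.

First, \emph{the only critical value of $G_0$ is $0$}. Indeed, at a critical point, $(\theta,\xi)$ and $(\theta,\eta)$ both belong to $\{\partial_\xi S=0\}$, and $\partial_\theta S$ takes the same value at these two points. They correspond to the same point of $L$, and thus $\xi=\eta$.

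Second, \emph{we have $\partial_sG_s<A$ at every critical point of $G_s$}. Indeed, at such a point, $(\theta-s,\xi)$ belongs to $\{\partial_\xi S=0\}$ and so corresponds to a point $(\theta-s,p)$ of $L$. Then $\partial_sG_s=-\partial_\theta S(\theta-s,\xi)=A-p$, and $p>0$.

By the first observation and property (a), the top class of $Y$ is represented by a cycle $\sigma$ in $\{G_0\leq\varepsilon\}$. By the second observation, Lemma~\ref{l.transport} provides an isotopy $(\Psi_s)_{s\in[0,1]}$ of $Y$ such that $G_s\circ\Psi_s\leq G_0+As$. Let $\Sigma$ be the image of the chain $[0,1]\times\sigma$ under the map
$$[0,1]\times Y\to E,\qquad(s,y)\mapsto(s\bmod1,\ \Psi_s(y)).$$
This chain lies in $\{G\leq A+\varepsilon\}$. Modulo $E^-$, its boundary is $\{0\}\times(\sigma+\Psi_1\sigma)$.

Since $G_1=G_0$, both cycles $\sigma$ and $\Psi_1\sigma$ lie in $\{G_0\leq A+\varepsilon\}$. They are homologous in $(Y,Y^-)$. By the first observation and property (a) again, there is a chain $\Sigma'$ in $\{G_0\leq A+\varepsilon\}$ whose boundary is $\sigma+\Psi_1\sigma$ modulo $Y^-$. Hence
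$$Z=\Sigma+\{0\}\times\Sigma'$$
is a cycle of degree $N+2$ in $\{G\leq A+\varepsilon\}$.

Let us check that its class is not zero. Cutting $E$ along $\{0\}\times Y$, we get maps
$$H_{N+2}(E,E^-)\to H_{N+2}\big(E,\ E^-\cup(\{0\}\times Y)\big)\simeq H_{N+1}(Y,Y^-),$$
where the isomorphism is the suspension isomorphism. The first map discards $\Sigma'$, and the second one sends the class of $\Sigma$ to the class of $\sigma$, which is not zero. Thus $Z$ represents the top class of $E$. Since $\varepsilon$ is arbitrary, $c_+(\Lambda)-c_-(\Lambda)\leq A$.

When $V$ is finite, we repeat the argument with the functions $S(\theta+s,\xi)-S(\theta,\eta)$. Their derivative in $s$ at a critical point is $p-A<V-A$, and we get $c_+(\Lambda)-c_-(\Lambda)\leq V-A$.
\end{proof}

\section{Area preserving actions}\label{s.area}

Let $\tilde f$ be an element of the universal cover of $\homeo^+(P)$, represented by an isotopy $(f_t)$ from the identity to $f$. If $x$ lies outside the compact set $\{f_t^{-1}(0),\,t\in[0,1]\}$, we denote by $\delta_{\tilde f}(x)$ the variation of $\theta$ along the path $t\mapsto f_t(x)$. The germ of this function at the end of $P$, that is, when $p$ tends to $V$, depends only on $\tilde f$. Near the end we have
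$$\delta_{\tilde f\tilde h}=\delta_{\tilde f}\circ h+\delta_{\tilde h},\qquad\delta_\zeta=1 .$$

\begin{prop}\label{p.commutators}
Let $\tilde h$ be a product of $k$ commutators of lifts of area preserving elements of $\homeo^+(P)$. Then
$$\liminf_{p\to V}\ \delta_{\tilde h}(\theta,p)\leq2k ,$$
where the lower limit is taken over all the points $(\theta,p)$ tending to the end of $P$.
\end{prop}

Before proving the proposition, we deduce the first two theorems.

\begin{proof}[Proof of Theorem~\ref{t.area}]
Let $e$ be the Euler number of the action, and let $d\geq1$. A subgroup of index $d$ in $\Gamma_g$ is the group of a surface of genus $k=d(g-1)+1$, and its action has Euler number $de$. Thus $\zeta^{de}$ is a product of $k$ commutators as in the proposition, and so is its inverse. The corresponding functions $\delta$ are the constants $de$ and $-de$. Hence $d|e|\leq2d(g-1)+2$. It remains to divide by $d$ and to let $d$ tend to infinity.
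\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.perfect}]
For every lift $\tilde h$ of the given map, the function $\delta_{\tilde h}$ is equal near the end to $|z|^2/2\pi$ plus a constant. It tends to $+\infty$, so by the proposition $\tilde h$ is not a product of commutators of lifts of area preserving homeomorphisms.
\end{proof}

In order to use the index we must replace our homeomorphisms by elements of $\cG$. Say that a sequence $(f_n)$ in $\cG$ \emph{converges to $\tilde f$ near the end} if there is $A_*<V$ such that $f_n\to f$ and $\delta_{f_n}\to\delta_{\tilde f}$ uniformly on the compact subsets of $\{p>A_*\}$.

\begin{lemm}\label{l.approx}
Let $\tilde f$ be a lift of an area preserving element of $\homeo^+(P)$. Then there is a sequence $(f_n)$ in $\cG$ such that, near the end, $(f_n)$ converges to $\tilde f$ and $(f_n^{-1})$ converges to $\tilde f^{-1}$.
\end{lemm}

The proof is postponed to the appendix.

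\begin{proof}[Proof of Proposition~\ref{p.commutators}]
Convergence near the end is compatible with products. This follows from the cocycle relations for $\delta$, and from the fact that a homeomorphism of $P$ sends neighbourhoods of the end to neighbourhoods of the end. We apply Lemma~\ref{l.approx} to each of the $2k$ lifts that occur in $\tilde h$. We obtain a sequence $(h_n)$ that converges to $\tilde h$ near the end, and such that each $h_n$ is a product of $k$ commutators in $\cG$.

Thus $h_n$ is a word of length $4k$ whose letters come in pairs of mutually inverse elements. Since $i_A(f^{-1})=-i_A(f)$, applying inequality~\eqref{e.qa} $4k-1$ times gives
\begin{equation}\label{e.bound}
|i_A(h_n)|\leq2k\,w(A)\qquad\text{for every $n$ and every $A\in(0,V)$.}
\end{equation}

Assume that the conclusion fails. Then there are $m>2k$ and $A_0<V$ such that $\delta_{\tilde h}>m$ on $\{p\geq A_0\}$. Increasing $A_0$, we may assume that $\delta_{h_n}\to\delta_{\tilde h}$ uniformly on the compact subsets of this set. Let $A_1\in(A_0,V)$. For $n$ large enough we have $\delta_{h_n}>m$ on $\{A_0\leq p\leq A_1\}$. Lemma~\ref{l.area} and inequality~\eqref{e.bound} then give
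$$m(A_1-A_0)\leq i_{A_1}(h_n)-i_{A_0}(h_n)\leq2k\big(w(A_0)+w(A_1)\big).$$
The two extreme terms do not involve $n$, and we now let $A_1$ tend to $V$. If $V=+\infty$, the right-hand side is $2k(A_0+A_1)$, and dividing by $A_1$ we get $m\leq2k$. If $V$ is finite, then $w(A_1)$ tends to $0$ and $w(A_0)\leq V-A_0$, so that again $m\leq2k$. In both cases this is a contradiction.
\end{proof}

\section{Analytic actions}\label{s.analytic}

We will build the action of $\Gamma_2$ from two pairs of analytic diffeomorphisms whose commutators are both conjugate to a translation. Its Euler number will be the difference between two indices.

\subsection{The index of a lifted Brouwer homeomorphism}

Let $h$ be a \emph{Brouwer homeomorphism}, that is, an element of $\homeo^+(\bbR^2)$ with no fixed point. As in \cite{LeR}, for a path $\gamma$ we denote by $I(h,\gamma)$ the angular variation, counted in turns, of the vector $h(y)-y$ when $y$ runs along $\gamma$. Since the plane is simply connected, it depends only on the end-points of $\gamma$.

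Let $\tilde h=(h_t)$ be a lift of $h$. For $x\neq y$, let $\rot(\tilde h;x,y)$ be the angular variation of $h_t(y)-h_t(x)$ when $t$ goes from $0$ to $1$. Choose a point $x$ and a path $\gamma$ from $x$ to $h(x)$, and let
$$J(\tilde h)=\rot(\tilde h;x,h(x))-I(h,\gamma).$$

\begin{lemm}\label{l.J}
The number $J(\tilde h)$ is an integer which does not depend on $x$. It is invariant under conjugacy, and $J(\zeta\tilde h)=J(\tilde h)+1$.
\end{lemm}

\begin{proof}
Both terms measure a variation of angle from $h(x)-x$ to $h^2(x)-h(x)$, so their difference is an integer. It depends continuously on $x$, and hence is constant. Let $(\Phi_s)$ be an isotopy starting at the identity. The integer associated to the isotopy $(\Phi_sh_t\Phi_s^{-1})_t$, the point $\Phi_s(x)$ and the path $\Phi_s(\gamma)$ depends continuously on $s$, so it is constant too. Finally, a full turn adds $1$ to the first term and does not affect the second one.
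\end{proof}

\subsection{Construction of the action}

We identify the plane with $\bbC$. Fix an integer $n$, let $\varphi(r)=\frac n2\log_2(1+r^2)$, and consider the real analytic diffeomorphisms
$$D(z)=2z,\qquad W(z)=e^{2i\pi\varphi(|z|)}z,\qquad T(z)=z+v,$$
where $v>0$ will be chosen in a moment. We have
$$WDW^{-1}(z)=2z\,e^{2i\pi(\varphi(2|z|)-\varphi(|z|))},$$
and $\varphi(2r)-\varphi(r)=n+O(r^{-2})$ when $r$ tends to infinity. Since $n$ is an integer, it follows that $WDW^{-1}(z)=2z+B(z)$, where $|B|$ is bounded by some constant $K$. We choose $v>3K$, and we let $h=[TW,D]$. A direct computation gives
$$h(z)=z-v+B(z/2-v),\qquad[T,D](z)=z-v .$$
In particular $\mathrm{Re}(h(z)-z)\leq K-v<0$, and $h$ is a Brouwer homeomorphism.

\begin{lemm}\label{l.conjugacy}
There is an orientation preserving real analytic diffeomorphism $\Phi$ of the plane such that $h=\Phi^{-1}[T,D]\Phi$.
\end{lemm}

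\begin{lemm}\label{l.value}
The commutators of lifts satisfy $J([\tilde T\tilde W,\tilde D])=n$ and $J([\tilde T,\tilde D])=0$.
\end{lemm}

\begin{proof}[Proof of Theorem~\ref{t.analytic}]
Let the generators act by
$$\alpha_1=TW,\qquad\beta_1=D,\qquad\alpha_2=\Phi^{-1}D\Phi,\qquad\beta_2=\Phi^{-1}T\Phi,$$
and let the other ones, if any, act trivially. Then $[\alpha_1,\beta_1]=h$ and $[\alpha_2,\beta_2]=h^{-1}$, so this is an analytic action of $\Gamma_g$. Its Euler number $e$ is given by
$$[\tilde T\tilde W,\tilde D]=\zeta^e\,\tilde\Phi^{-1}[\tilde T,\tilde D]\tilde\Phi .$$
We apply $J$ to both sides. Lemmas~\ref{l.J} and~\ref{l.value} give $e=n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.conjugacy}]
Each iteration of $h$ decreases the real part by at least $v-K$. Thus $h$ generates a free and properly discontinuous action of $\bbZ$. The quotient is an orientable real analytic surface with fundamental group $\bbZ$, so it is diffeomorphic to the cylinder $\bbC/v\bbZ$. Two real analytic manifolds that are diffeomorphic are analytically diffeomorphic (Whitney, Morrey, Grauert; see \cite[chapter 2, section 5]{Hir}). Lifting such a diffeomorphism, we get an analytic conjugacy between $h$ and one of the maps $z\mapsto z\pm v$. We correct the sign by composing with $z\mapsto-z$, and then the orientation by composing with $z\mapsto\bar z$, if necessary.
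\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.value}]
A commutator of lifts does not depend on the choice of the lifts. We use the isotopies
$$D_t(z)=2^tz,\qquad W_t(z)=e^{2i\pi t\varphi(|z|)}z,\qquad T_t(z)=z+tv .$$
All the maps $[T_t,D_t]$ are translations, so both terms of $J([\tilde T,\tilde D])$ vanish.

The lift $\tilde h=[\tilde T\tilde W,\tilde D]$ is represented by $h_t=[T_tW_t,D_t]$. When $r$ tends to infinity, $\varphi(2^tr)-\varphi(r)$ tends to $nt$, uniformly in $t\in[0,1]$. Hence $h_t(z)/z$ tends uniformly to $e^{2i\pi nt^2}$ when $z$ tends to infinity, and $\rot(\tilde h;-z,z)$ tends to $n$.

Consider the connected set of pairs $(x,y)$ such that $|x-y|>2K$. For such a pair, $h(y)-h(x)$ differs from $y-x$ by at most $2K$, so these two vectors make an angle of less than a quarter of a turn. The continuous function $\rot(\tilde h;x,y)$ is congruent to this angle modulo $1$. Therefore $|\rot(\tilde h;x,y)-n|<1/4$ on the whole set. This applies to the pair $(x,h(x))$, since $|h(x)-x|\geq v-K>2K$. On the other hand all the vectors $h(y)-y$ lie in an open half-plane, so $|I(h,\gamma)|<1/2$ for every path $\gamma$. The integer $J(\tilde h)$ is at distance less than $3/4$ from $n$, and thus it equals $n$.
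\end{proof}

\appendix
\section{Approximation near the end}

We need three classical facts. All maps preserve the orientation.

\begin{enumerate}
\item \emph{The compactly supported area preserving diffeomorphisms of $P$ are dense among the area preserving homeomorphisms, for the compact-open topology.} Indeed, let $f$ be such a homeomorphism and $\Delta\subset P$ a closed round disk. By the Schoenflies theorem, $f_{|\Delta}$ extends to a homeomorphism supported in a larger closed round disk $\Delta'\subset P$. The curve $f(\partial\Delta)$ has measure zero, so the Oxtoby--Ulam theorem (\cite{OU}), applied in the annulus between $\Delta$ and $\Delta'$, allows us to make the extension area preserving. It is then a uniform limit of compactly supported area preserving diffeomorphisms (Oh, Sikorav; see \cite{Oh,Mul}).

\item \emph{A germ of area preserving diffeomorphism between two points of an open disk extends to an area preserving diffeomorphism with compact support in that disk.} Join the germ to the identity by a path of germs, and cut off the Hamiltonian.

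\item \emph{A compactly supported area preserving diffeomorphism of $\bbS^1\times(0,V)$ belongs to $\cG$ if it has an angular displacement function with compact support and zero integral.} The first condition says that it is isotopic to the identity with compact support, and the second one that its flux vanishes (see \cite[chapter 10]{MS}).
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{l.approx}]
By the first fact, $f$ is the limit of a sequence $(\phi_n)$ of compactly supported area preserving diffeomorphisms of $P$. The inverses converge as well. Choose a closed disk $\Delta$, centered at the origin and of area $A'<V$, whose interior contains the path $t\mapsto f_t^{-1}(0)$. For $n$ large, $\phi_n^{-1}(0)$ lies in the interior of $\Delta$. Using the second fact, we compose $\phi_n$ on the right with a map supported in $\Delta$ which coincides with $\phi_n^{-1}$ near the origin. We get an area preserving diffeomorphism $\psi_n$ which is the identity near the origin and equals $\phi_n$ outside $\Delta$.

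Let $d_n$ be the angular displacement function of $\psi_n$ on $P\setminus\{0\}$ that vanishes near the origin. Near the end it is equal to some integer $l_n$. Modulo $1$, the functions $d_n$ converge to $\delta_{\tilde f}$ uniformly on the compact subsets of $P\setminus\Delta$. Since this set is exhausted by compact annuli, there are integers $m_n$ such that $d_n+m_n$ converges to $\delta_{\tilde f}$ in the same sense.

Choose a sequence $A''_n\in(A',V)$ tending to $V$, and smooth functions $\chi_n:(0,V)\to\bbR$ such that
$$\chi_n=0\text{ near }0,\qquad\chi_n=m_n\text{ on }[A',A''_n],\qquad\chi_n=-l_n\text{ near }V .$$
The function $d_n+\chi_n(p)$ has compact support. By modifying $\chi_n$ in a compact subset of $(A''_n,V)$, we make its integral vanish. Let $\tau_n(\theta,p)=(\theta+\chi_n(p),p)$ and $f_n=\psi_n\tau_n$. Then $(d_n+\chi_n)\circ\tau_n$ is an angular displacement function for $f_n$, with compact support and zero integral. By the third fact, $f_n\in\cG$.

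On the annulus $\{A'\leq p\leq A''_n\}$ we have $f_n=\phi_n$ and $\delta_{f_n}=d_n+m_n$. Thus $(f_n)$ converges to $\tilde f$ near the end. Every compact subset of $P\setminus f(\Delta)$ is eventually included in the image of this annulus under $\phi_n$, where $f_n^{-1}=\phi_n^{-1}$. Since $\delta_{f_n^{-1}}=-\delta_{f_n}\circ f_n^{-1}$, the sequence $(f_n^{-1})$ converges to $\tilde f^{-1}$ near the end.
\end{proof}

\end{document}
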